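\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbf P}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Explosions in activated random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that activated random walk on $\Z^d$ is explosive above its critical density: in any supercritical stationary ergodic background of sleeping particles, waking one particle causes unending activity with positive probability. This settles a conjecture of Rolla which was known for $d=1$. For independent backgrounds we also show that the explosion spreads linearly and has a deterministic convex limit shape. An example shows that linear growth can fail without independence.
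\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}
Activated random walk is a system of active and sleeping particles on $\Z^d$. Active particles perform independent simple random walks at rate one. A particle which is alone falls asleep at rate $\lambda$, and wakes when another particle arrives at its site. Fix $d\ge1$ and $\lambda\in(0,\infty)$. We say that the system \emph{fixates} if every site emits finitely many jumps and \emph{explodes} if every site emits infinitely many.

\begin{theorem}[\cite{RSZ}]\label{thm:rsz}
There is $\rho_c$ such that a stationary ergodic configuration of active particles with mean density $\rho$ almost surely fixates if $\rho<\rho_c$ and almost surely explodes if $\rho>\rho_c$.
\end{theorem}

It is known that $0<\rho_c<1$; see \cite{RS,ST,AFG} and the references there. Theorem \ref{thm:rsz} requires all particles to start awake. A configuration of sleepers never moves, whatever its density. Rolla \cite{Rol} conjectured that above $\rho_c$ such a configuration is nevertheless unstable, in that one active particle can set off the whole lattice. In the sandpile language of Fey, Levine, and Peres \cite{FLP}, it should be \emph{explosive}. For $d=1$ this was proved by Brown, Hoffman, and Son \cite{BHS} for independent backgrounds, and by Forien, Hoffman, Johnson, Meisel, Richey, and Rolla \cite{F+} for ergodic ones.

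One may also ask how an explosion spreads. When $\lambda=0$ the system is the frog model, which has a limit shape \cite{AMP,RaS}. Bou-Rabee \cite{BR} proved a shape theorem for exploding Abelian sandpiles. To our knowledge, for $\lambda>0$ even linear growth has not been established throughout the supercritical phase, in any dimension.

\subsection{Main results}
Our first result is Rolla's conjecture in every dimension.

\begin{theorem}\label{thm:explode}
Let $\eta$ be a stationary ergodic configuration of active and sleeping particles with mean density $\rho\in(\rho_c,\infty)$. For almost every $\eta$, each configuration which agrees with $\eta$ off a finite set and contains an active particle explodes with positive probability. If $\eta$ has a positive density of active particles, then it explodes almost surely.
\end{theorem}

The threshold is exact: when $\rho<\rho_c$, Theorem \ref{thm:rsz} and monotonicity give fixation whichever particles of $\eta$ are woken.

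Next, start from a configuration of sleepers and wake those in a finite set $A$. A site is \emph{reached} once it has held an active particle; sites of $A$ count as reached at time zero. Let $T_A(x)$ be the time at which $x$ is reached.

\begin{theorem}\label{thm:shape}
Let $\rho\in(\rho_c,1]$, and let each site hold a sleeping particle independently with probability $\rho$. There is a norm $\mathcal N$ on $\R^d$, depending only on $d,\lambda,\rho$, with the following property. For every finite nonempty $A$, almost surely either all activity stops in finite time or
\[
T_A(x)=\mathcal N(x)+o(|x|)\qquad\text{as }|x|\to\infty .
\]
The second alternative has positive probability.
\end{theorem}

Thus, if activity persists, the set reached by time $t$ lies between the lattice points of $\{\mathcal N\le(1-\eps)t\}$ and $\{\mathcal N\le(1+\eps)t\}$ for all large $t$. Ergodicity alone does not suffice for this.

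\begin{theorem}\label{thm:counter}
There is a stationary ergodic configuration of sleepers with density larger than $\rho_c$ such that, almost surely, $\limsup_n T_A(ne_1)/n=\infty$ for every finite $A$.
\end{theorem}

\subsection{Proof outline}
We adapt the strategy of \cite{BR}, which has two parts. The first deduces explosion of the lattice from a cell problem, posed on a finite cube with a frozen odometer outside. The second replaces the true source by a random source which is large enough to explode, called there the last-wave. The time one such source needs to cover another is exactly subadditive. In \cite{BR} the cell problem is solved, and the two kinds of arrival time are compared, using deterministic filling rules. Activated random walk has no such rules, and we must work at every density above $\rho_c$.

Section \ref{sec:frozen} sets up frozen toppling. By an observation of Levine and Liang \cite{LL}, the final state of a saturated cube has a law which does not depend on its boundary odometer, provided that odometer is deterministic. Inside a larger system it is random. In Section \ref{sec:cell} we show that at most scales it is well approximated by a member of a small deterministic family, which permits a union bound. The pigeonholing over scales is in the spirit of coarse differentiation \cite{EFW}. We conclude that a saturated cube retains a deterministic density $\rho_*\le\rho_c$. This statement is part of the density conjecture \cite{LS}, proved for $d=1$ in \cite{HJJ,For}. We need it as a tool in all dimensions and prove it from scratch.

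It follows that on a background of density $\rho>\rho_c$ the odometer is, macroscopically, strictly superharmonic wherever it is positive. It is also nonnegative with bounded Laplacian. In Section \ref{sec:criterion} a Hopf-type argument shows that such a function cannot vanish in the interior, which gives Theorem \ref{thm:explode}. Section \ref{sec:shape} carries out the subadditive argument. There we must also show that thin tendrils do not run ahead of the front; the restart argument used for this resembles those for the contact process \cite{GM}. Section \ref{sec:counter} contains the counterexample.

\subsection*{Notation and conventions}
\begin{itemize}
\item $\N=\{0,1,\dots\}$, $|x|$ is the Euclidean norm, and $\Lambda(x,r)=\{y\in\Z^d:|y-x|_\infty\le r\}$.
\item A cube of side $L$ has $L^d$ sites. Its outer vertex boundary is $\partial Q$, and $\bar Q=Q\cup\partial Q$.
\item $\Delta f(x)=\frac1{2d}\sum_{y\sim x}(f(y)-f(x))$, so that $\Delta|x|^2=1$.
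\item $\langle f,g\rangle=\sum_x f(x)g(x)$. For a particle configuration $\sigma$, we write $\sigma(B)=\sum_{x\in B}\sigma(x)$.
\item $Gf=G_Qf$ solves $-\Delta Gf=f$ in $Q$ and vanishes off $Q$. Its kernel is $G(x,y)$.
\item $C,c$ are positive constants whose values may vary. They never depend on the length scales or on $\eps$, $\delta$, $\theta$. How large a scale must be may depend on all fixed parameters.
\end{itemize}

\section{Frozen toppling}\label{sec:frozen}

\subsection{Potential theory preliminaries}
If $Q$ has side at most $L$ and $|f|\le1$, then
\begin{equation}\label{eq:green}
|Gf|\le CL^2,\qquad G(x,x)\le CL,\qquad |Gf(x)-Gf(y)|\le CL|x-y| .
\end{equation}
For the last bound, extend $Gf$ to a periodic function $F$ by odd reflection, so that $|\Delta F|\le1$. Write $F=e^{L^2\Delta}F-\int_0^{L^2}e^{t\Delta}\Delta F\,dt$, and use that the time-$t$ heat kernels from adjacent sites differ by at most $Ct^{-1/2}$ in $\ell^1$.

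If $t\ge1$ and $|\Delta f|\le K$ on $\Lambda(x,2t)$, then
\begin{align}
|f(x)|&\le C\Big(t^{-d}\sum_{y\in\Lambda(x,2t)}f(y)^2\Big)^{1/2}+CKt^2,\label{eq:mean}\\
\max_{\Lambda(x,t)}f&\le C\big(f(x)+Kt^2\big)\qquad\text{if $f\ge0$ on $\Lambda(x,2t+1)$.}\label{eq:harnack}
\end{align}
Indeed, $f$ is within $CKt^2$ of a harmonic function on $\Lambda(x,2t)$, to which the mean value and Harnack inequalities apply \cite[Chapter 6]{LaL}.

\subsection{Stacks and odometers}
We use the site-wise construction of \cite{RS}. Let $\sigma(x)$ be the initial number of particles at $x$, and let $D\subset\{\sigma=1\}$ be the set of initial sleepers. Each site carries an independent \emph{stack} on $(0,\infty)$. It consists of a rate-one Poisson process of jump instructions, each pointing to a uniform neighbor, and a rate-$\lambda$ Poisson process of sleep instructions. Sites of $D$ have an extra sleep instruction at $0$. A site reads its stack at a speed equal to its current number of active particles. A lone particle is asleep exactly when the last instruction read at its site is a sleep instruction.

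Let $\xi_{x,j}$ be the target of the $j$th jump instruction at $x$. Let the \emph{mark} $s_{x,k}\in\{0,1\}$ indicate a sleep instruction after exactly $k$ jump instructions. The marks are independent Bernoulli variables of mean $\lambda/(1+\lambda)$, except that $s_{x,0}=1$ for $x\in D$. After $v(y)$ jumps from each site $y$, the mass at $x$ is
\[
m_v(x)=\sigma(x)-v(x)+\sum_{y\sim x}\#\{j\le v(y):\xi_{y,j}=x\}.
\]
Call $v$ \emph{stable} at $x$ if $m_v(x)\le s_{x,v(x)}$. Otherwise it is \emph{legal} to topple $x$, that is, to execute its next jump.

Given a cube $Q$ and $b:\partial Q\to\N$, execute the first $b(y)$ jumps at each $y\in\partial Q$, freeze all sites off $Q$, and topple legally in $Q$ until it is stable. Denote the resulting odometer by $u^{Q,b}$ and the final mass by $\tau^{Q,b}\in\{0,1\}^Q$. Legal topplings cannot overtake a stable function $v$ with larger boundary values. Indeed, at the first site $x$ where they would do so, the mass is at most $m_v(x)\le s_{x,v(x)}$. This is the least action principle. It shows that $u^{Q,b}$ does not depend on the order of topplings, and it has the following consequences for $u=u^{Q,b}$.
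\begin{enumerate}
\item[(C1)] Let $B\subset Q$ be a cube. If $b'\le u$ on $\partial B$, then $u^{B,b'}\le u$ on $B$. If $b'\ge u$ on $\partial B$, then $u^{B,b'}\ge u$ on $B$. When $b=0$ and $u$ is extended by zero, the latter holds for every cube $B$.
\item[(C2)] Increasing $\sigma$ or shrinking $D$ increases $u$. Removing from $D$ sites where $u>0$ does not change $u$.
\end{enumerate}
Put $u_\infty=\sup_Q u^{Q,0}$. As usual \cite{RS,Rol}, we identify explosion with the event $u_\infty\equiv\infty$.

We also use the \emph{restart property}. Suppose jumps are executed one at a time, each site being chosen on the basis of the jumps executed so far and the marks preceding them, and suppose this stops at a finite odometer $v$. Then the remaining jumps and the marks $s_{x,k}$, $k\ge v(x)$, are a fresh copy of the original ones, with sleeping set $D\cap\{v=0\}$.

Let $N_\ell$ be the number of particles which remain when one active particle per site is stabilized in a cube of side $\ell$ with $b=0$. The next lemma is taken from \cite{LL} and \cite{For}.

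\begin{lemma}\label{lem:stat}
Let $B$ be a cube of side $\ell$ disjoint from $D$, and let $\sigma,b$ be deterministic. Then $\tau^{B,b}(B)$ is stochastically dominated by $N_\ell$, and has the law of $N_\ell$ if $\sigma\ge1$ on $B$.
\end{lemma}
\begin{proof}
Condition on the stacks of $\partial B$ and add the incoming particles to $\sigma$. We may then take $b=0$. If $\sigma\ge1$, topple sites holding at least two particles until each site holds one, and restart.

It remains to see that adding a particle stochastically increases the final mass. Force the new particle to follow the jump instructions until it leaves $B$, and then stabilize $\sigma$ with the remaining stacks. The total odometer is stable, so it dominates the legal one and expels at least as many particles. By the restart property, the mass it leaves has the law of the final mass for $\sigma$.
\end{proof}

\subsection{Martingale estimates}
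Write $e_v=m_v-\sigma-\Delta v$ for the error caused by the randomness of the jumps. For a cube $B$ of side $\ell$ and $\eps\in(0,1]$, let
\[
\varphi_B(x)=\min\{1,\ \mathrm{dist}_\infty(x,B^c)/(\eps\ell)\}.
\]
Martingales like those below go back to the study of internal DLA \cite{LBG}.

\begin{lemma}\label{lem:noise}
Fix $K\ge1$ and let $L$ be large. Let $Q$ have side at most $L$, and let $\sigma\le K$, $b\le KL^2$ and $D$ be deterministic. Let $v$ be either $u^{Q,b}$ or the odometer obtained by toppling only sites with at least two particles. Let $h$ be the harmonic extension of $b$. With probability at least $1-\exp(-L^{1/7})$,
\begin{equation}\label{eq:noise1}
|v-h-G(\sigma-m_v)|\le L^{8/5}\quad\text{on }Q,
\end{equation}
and in particular $v\le CKL^2$. Given a cube $B\subset Q$ of side $\ell\ge L^{9/10}$ and $\eps\in[1/\log L,1]$, with the same probability
\begin{equation}\label{eq:noise2}
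|\langle\varphi_B,e_v\rangle|\le\eps\ell^d .
\end{equation}
\end{lemma}
\begin{proof}
Stop the toppling if the odometer reaches $C_1KL^2$ at some site, where $C_1$ is large. For $\varphi$ supported in $Q$, the stopped odometer satisfies
\[
\langle\varphi,e_v\rangle=\sum_{y\in\bar Q}\sum_{j\le v(y)}\big(\varphi(\xi_{y,j})-\varphi(y)-\Delta\varphi(y)\big).
\]
In the order of toppling, this is a martingale. An increment at $y$ is at most $2\max_{x\sim y}|\varphi(x)-\varphi(y)|$ in size, and the squares of these bounds sum to at most $CKL^2\langle\varphi,-\Delta\varphi\rangle$. By the Azuma--Hoeffding inequality,
\[
\PP(|\langle\varphi,e_v\rangle|>t)\le2\exp\Big(-\frac{ct^2}{KL^2\langle\varphi,-\Delta\varphi\rangle}\Big).
\]
Take $\varphi=G(x,\cdot)$, for which $\langle\varphi,-\Delta\varphi\rangle=G(x,x)\le CL$, and $t=L^{8/5}$. Since $v=h+G(\sigma-m_v)+Ge_v$, a union bound over $x$ gives \eqref{eq:noise1} for the stopped odometer. As $m_v\ge0$, this shows that the stopping level was not reached. For \eqref{eq:noise2}, use $\langle\varphi_B,-\Delta\varphi_B\rangle\le C\ell^{d-2}/\eps$. The exponent is then at least $c\eps^3L^{7/10}/K$.
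\end{proof}

\subsection{Replacing the boundary odometer}
An approximation of the odometer on $\partial B$ determines the mass in $B$ up to a small error.

\begin{lemma}\label{lem:sandwich}
In the setting of Lemma \ref{lem:noise}, let $u=u^{Q,b}$ and $\tau=\tau^{Q,b}$. Let $F:\partial B\to[-KL^2,KL^2]$ be deterministic and set
\[
b^-=\lfloor F-\eps^2\ell^2\rfloor_+,\qquad b^+=\lceil F+\eps^2\ell^2\rceil_+ .
\]
With probability at least $1-\exp(-L^{1/8})$, if $|u-F|\le\eps^2\ell^2$ on $\partial B$, then
\[
\tau^{B,b^+}(B)-C\eps\ell^d\le\tau(B)\le\tau^{B,b^-}(B)+C\eps\ell^d .
\]
\end{lemma}
\begin{proof}
We may assume that \eqref{eq:noise2} holds for $u$ and for both $u^{B,b^\pm}$. Let $f=u-u^{B,b^-}$. By (C1), $f\ge0$ on $B$, and $0\le f\le3\eps^2\ell^2$ on $\partial B$. On $\bar B$ the function $\varphi_B$ is a minimum of affine functions, so $\Delta\varphi_B\le0$ in $B$. Hence
\[
\langle\varphi_B,\tau-\tau^{B,b^-}\rangle\le\langle\Delta\varphi_B,f\rangle+2\eps\ell^d
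\le3\eps^2\ell^2\sum_{y\in\partial B}\Delta\varphi_B(y)+2\eps\ell^d\le C\eps\ell^d .
\]
Both masses take values in $\{0,1\}$, and $\varphi_B=1$ on all but $C\eps\ell^d$ sites of $B$. This proves the upper bound. For the lower bound, use $f=u^{B,b^+}-u$.
\end{proof}

\section{The cell problem}\label{sec:cell}

\subsection{The density of a saturated cube}

\begin{prop}\label{prop:lln}
There is $\rho_*\in[0,1]$ such that, for every $\delta>0$ and all large $L$,
\[
\PP(|L^{-d}N_L-\rho_*|>\delta)\le\exp(-L^c).
\]
\end{prop}
\begin{proof}
Let $Q=\{1,\dots,L\}^d$, $\sigma\equiv1$, $D=\emptyset$ and $b=0$, so that $N_L=\tau(Q)$. Let $\mu_\ell=\ell^{-d}\mathbf EN_\ell$, and set
\[
\beta=\tfrac1{100d},\qquad \eps=\eps_L=(\log L)^{-1/(50d)},\qquad\gamma=\eps^{-3d}.
\]
A \emph{scale} is a power of two $\ell\in[L^{1-2\beta},L^{1-\beta}]$, and we write $n=L/\ell$. We show that $L^{-d}N_L$ is close to $\mu_\ell$ for most scales $\ell$.

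\emph{Step 1: Most scales are regular.}
Use the norm $\|f\|^2=(L+1)^{-d}\sum_Qf^2$. The functions $2^{d/2}\prod_i\sin(\pi k_ix_i/(L+1))$, for $k\in Q$, form an orthonormal basis of eigenfunctions of $G$, with eigenvalues at most $C(L/|k|_\infty)^2$. The coefficients of any $\zeta\in\{0,1\}^Q$ satisfy $\sum_k\hat\zeta_k^2\le1$. Say that $\zeta$ is \emph{$\ell$-regular} if
\[
\sum_{n/\gamma<|k|_\infty\le\gamma n}\hat\zeta_k^2\le\gamma^{-8}.
\]
Each $k$ occurs in this sum for at most $2\log_2\gamma+1$ scales. So $\zeta$ is regular at all but $\gamma^8(2\log_2\gamma+1)\le\sqrt{\log L}$ scales.

\emph{Step 2: Regular configurations have few potentials.}
Fix a scale $\ell$, let $r=\ell^2\gamma^{-2}$, and let $\Pi$ be the projection onto the modes $|k|_\infty\le n/\gamma$. If $\zeta$ is $\ell$-regular, then
\[
\|G\zeta-\Pi G\zeta\|\le C(\gamma\ell)^2\gamma^{-4}+C(\ell/\gamma)^2\le Cr.
\]
Let $\mathcal Z$ be a maximal family of $\ell$-regular configurations whose projections $\Pi G\zeta$ are pairwise at least $r$ apart. Every $\ell$-regular $\tau$ then has a partner $\zeta\in\mathcal Z$ with
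\begin{equation}\label{eq:net}
\|G(\tau-\zeta)\|\le Cr .
\end{equation}
The projections lie in an ellipsoid with semi-axes $a_k=C(L/|k|_\infty)^2\ge r$. Comparing volumes gives $|\mathcal Z|\le\prod_k(3a_k/r)$, so
\begin{equation}\label{eq:entropy}
\log|\mathcal Z|\le\sum_{|k|_\infty\le n/\gamma}\log\Big(C\gamma^4\frac{(n/\gamma)^2}{|k|_\infty^2}\Big)\le C(n/\gamma)^d\log\gamma=o(\eps^2n^d).
\end{equation}
In particular $|\mathcal Z|\le\exp(L^{1/50})$.

\emph{Step 3: A union bound.}
Place cubes of side $\ell$, called blocks, on a grid of spacing $\ell+2$. Keep those whose $\ell$-neighborhood $B^*$ in the supremum norm lies in $Q$. The closures of the blocks are disjoint, and the blocks cover all but a fraction $\eps$ of $Q$.

For $\zeta\in\mathcal Z$, define $b^\pm$ on each block as in Lemma \ref{lem:sandwich}, with $F=G(1-\zeta)$. For fixed $\zeta$ and a fixed sign, the variables $\tau^{B,b^\pm}(B)$ are independent copies of $N_\ell$, by Lemma \ref{lem:stat}. By Hoeffding's inequality, their average is within $\eps\ell^d$ of $\mu_\ell\ell^d$ except with probability $2\exp(-\eps^2n^d)$. By \eqref{eq:entropy}, with probability at least $1-\exp(-L^c)$ this holds for all scales, all $\zeta\in\mathcal Z$ and both signs. We may also assume \eqref{eq:noise1} for $u=u^{Q,0}$, and the conclusion of Lemma \ref{lem:sandwich} for every scale, block and $\zeta$.

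Suppose that $\tau$ is $\ell$-regular, take $\zeta$ as in \eqref{eq:net}, and let $f=G(\tau-\zeta)$. By Markov's inequality, all but a fraction $\eps$ of the blocks satisfy $\sum_{B^*}f^2\le C\ell^dr^2/\eps$. Apply \eqref{eq:mean} with $t=c_0\eps\ell$ for a small constant $c_0$. On the boundary of such a block,
\[
|f|\le Cc_0^{-d/2}\eps^{-(d+1)/2}\gamma^{-2}\ell^2+Cc_0^2\eps^2\ell^2\le\eps^2\ell^2/2 .
\]
With \eqref{eq:noise1}, this gives $|u-F|\le\eps^2\ell^2$ on $\partial B$. Summing Lemma \ref{lem:sandwich} over these blocks yields
\begin{equation}\label{eq:scales}
|L^{-d}N_L-\mu_\ell|\le C\eps_L\qquad\text{for every scale $\ell$ at which $\tau$ is regular.}
\end{equation}

\emph{Step 4: Conclusion.}
Take independent samples with sides $L\le L'\le L^{1+\beta/2}$. They have at least $c\log L$ scales in common, so by Step 1 some common scale is regular for both. By \eqref{eq:scales},
\[
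\PP\big(|L^{-d}N_L-(L')^{-d}N_{L'}|>C\eps_L\big)\le2\exp(-L^c).
\]
Thus $|\mu_L-\mu_{L'}|\le C\eps_L$. These errors are summable along the iterates of $L\mapsto\lfloor L^{1+\beta/2}\rfloor$, with sum at most $C\eps_L$. Hence $\mu_L$ converges to some $\rho_*$.

Finally take $L'=L$. By Fubini's theorem, $L^{-d}N_L$ is within $C\eps_L$ of some constant except with probability $2\exp(-L^c)$. That constant is within $C\eps_L$ of $\mu_L$.
\end{proof}

\subsection{A macroscopic equation for the odometer}
Let $Q$ have side $L$. Say that $\sigma$ is \emph{$(\rho,\theta)$-even} on $Q$ if its average over every cube $\Lambda(y,\theta L)\subset Q$ with $y\in\Z^d$ is within $\theta$ of $\rho$. Write $Q_\eps=\{x\in Q:\mathrm{dist}_\infty(x,Q^c)>\eps L\}$.

\begin{prop}\label{prop:macro}
For $K\ge1$ and $\eps\in(0,1)$ there is $\theta>0$ such that the following holds for large $L$. Let $\sigma\le K$ be deterministic and $(\rho,\theta)$-even on $Q$, let $D$ be deterministic, and let $b$ be a constant $H\le KL^2$. With probability at least $1-\exp(-L^c)$, there is a $CKL$-Lipschitz function $W$ such that $|W-u^{Q,H}|\le\eps L^2$ on $\bar Q$ and, for every $x\in Q_\eps$,
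\begin{enumerate}
\item[(i)] $|\Delta W(x)|\le K$;
\item[(ii)] $|\Delta W(x)-(\rho_*-\rho)|\le\eps$ if $W(x)\ge3\eps L^2$;
\item[(iii)] $\Delta W(x)\le\rho_*-\rho+\eps$ if $D\cap\Lambda(x,\eps L)=\emptyset$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $\delta$ and $\theta$ to be small multiples of $\eps/K$. Write $u=u^{Q,H}$, $\tau=\tau^{Q,H}$ and $U=H+G(\sigma-\tau)$. Let $W(x)$ be the average of $U$ over $B_x=\Lambda(x,\theta L)$, and let $\ell$ be the side of $B_x$. By \eqref{eq:green}, $U$ and $W$ are $CKL$-Lipschitz and differ by at most $CK\theta L^2$. By Lemma \ref{lem:noise} we may assume $|u-U|\le L^{8/5}$. For $x\in Q_\eps$,
\begin{equation}\label{eq:lapW}
\Delta W(x)=\ell^{-d}\big(\tau(B_x)-\sigma(B_x)\big),
\end{equation}
which gives (i).

The function $U$ is Lipschitz and bounded by $CKL^2$. Rounding it on a grid therefore gives a deterministic family of functions $F$, of size bounded independently of $L$, one of which is within $\delta^2\ell^2/2$ of $U$ on $\bar Q$. Apply Lemma \ref{lem:sandwich}, with $\delta$ in place of $\eps$, to every $F$ and every $B_x$. We claim that the following also hold for all $F$ and $x$, with probability at least $1-\exp(-L^c)$:
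\begin{align}
\tau^{B_x,b^-}(B_x)&\le(\rho_*+\delta)\ell^d&&\text{if }D\cap B_x=\emptyset,\label{eq:awake}\\
|\tau^{B_x,b^\pm}(B_x)-\rho_*\ell^d|&\le\delta\ell^d&&\text{if }b^-\ge\eps L^2\text{ on }\partial B_x .\label{eq:sat}
\end{align}
The first follows from Lemma \ref{lem:stat} and Proposition \ref{prop:lln}. For the second, begin by toppling only those sites of $B_x$ which hold at least two particles. By \eqref{eq:noise1}, with high probability the resulting odometer is at least $\eps L^2-C\ell^2-L^{8/5}>0$ throughout $B_x$. Then every site has toppled and holds exactly one particle. By the restart property, the final mass given this event has the law of $N_\ell$, whatever $D$ is. Proposition \ref{prop:lln} gives \eqref{eq:sat}.

Now take the function $F$ which approximates $U$. Lemma \ref{lem:sandwich}, \eqref{eq:lapW} and \eqref{eq:awake} give (iii). If $W(x)\ge3\eps L^2$, then $u\ge2\eps L^2$ and $b^-\ge\eps L^2$ on $\partial B_x$, so \eqref{eq:sat} gives (ii).
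\end{proof}

By Hoeffding's inequality, an independent Bernoulli$(\rho)$ configuration is $(\rho,\theta)$-even on $Q$ with probability at least $1-\exp(-\sqrt L)$ for large $L$. So Proposition \ref{prop:macro} also applies to such backgrounds.

\subsection{Comparison with the critical density}

\begin{prop}\label{prop:critical}
$\rho_*\le\rho_c$.
\end{prop}
\begin{proof}
Let $0<\rho<\rho_*$, let $\sigma$ be independent Bernoulli$(\rho)$, and let $D=\emptyset$. Set $a=(\rho_*-\rho)/2$ and $r_k=\lceil4\sqrt{2^k/a}\rceil$. We claim that for large $k$,
\begin{equation}\label{eq:halve}
\PP\big(u^{\Lambda(x,r_k),2^k}(x)>2^{k-1}\big)\le\exp(-r_k^c).
\end{equation}
Apply Proposition \ref{prop:macro} to $Q=\Lambda(x,r_k)$ and $H=2^k$, with $\eps$ small in terms of $a$. Note that $L^2\le CH/a$. Let $y$ maximize $W(y)-a|y-x|^2$ over $Q_\eps\cup\partial Q_\eps$. If $y\in\partial Q_\eps$, then $W(y)\le H+C\eps L^2\le2H$ while $a|y-x|^2\ge4H$, so the maximum is negative. If $y\in Q_\eps$, then $\Delta W(y)\le a$, so $W(y)<3\eps L^2$ by (ii). In both cases $W(x)\le3\eps L^2$. Hence $u^{Q,H}(x)\le4\eps L^2\le H/2$, which proves \eqref{eq:halve}.

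Let $t_k=\sum_{j\le k}(r_j+1)\le Cr_k$. If $k_0$ is large, then with positive probability the event in \eqref{eq:halve} occurs for no $k>k_0$ and no $x\in\Lambda(0,t_{k-1})$. Suppose this is so, and let $V$ be any cube. By (C1), for each $k>k_0$,
\[
u^{V,0}\le2^k\text{ on }\Lambda(0,t_k)\quad\Longrightarrow\quad u^{V,0}\le2^{k-1}\text{ on }\Lambda(0,t_{k-1}).
\]
The hypothesis holds for large $k$, so $u^{V,0}(0)\le2^{k_0}$. Thus $u_\infty(0)<\infty$ with positive probability, and $\rho\le\rho_c$ by Theorem \ref{thm:rsz}.
\end{proof}

\section{A criterion for exploding}\label{sec:criterion}

\subsection{Growth of an active cube}
Let $M=5d$.

\begin{prop}\label{prop:grow}
For $\rho>\rho_c$ and $K\ge1$ there are $\theta,c_1>0$ such that the following holds for large integers $r$. Let $Q=\Lambda(x,Mr)$, let $\sigma\le K$ be $(\rho,\theta)$-even on $Q$, and suppose $D\cap\Lambda(x,r)=\emptyset$. Then
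\[
\PP\big(u^{Q,0}\ge c_1r^2\text{ on }\Lambda(x,4r)\big)\ge1-\exp(-r^c).
\]
\end{prop}
\begin{proof}
Take $x=0$ and $L=2Mr+1$. Let $\kappa=(\rho-\rho_*)/2$, which is positive by Proposition \ref{prop:critical}. Take $W$ from Proposition \ref{prop:macro}, with $\eps<\kappa$ small in terms of $\kappa,K,d$. Then $f=W+\eps L^2$ is nonnegative on $\bar Q$. If $R\le4\sqrt d\,r$ and $\Delta W\le-\kappa$ on $\{|z|<R\}$, the maximum principle gives
\begin{equation}\label{eq:parabola}
f(z)\ge\kappa(R^2-|z|^2)\qquad\text{for }|z|<R .
\end{equation}
By (iii), this applies with $R=r/2$. Hence $W\ge3\eps L^2$ on $\{|z|\le r/4\}$.

Suppose that $W<3\eps L^2$ somewhere in $\Lambda(0,4r)$, and let $y$ be a site of $Q$ nearest to the origin with $W(y)<3\eps L^2$. Then $R=|y|$ lies in $[r/4,4\sqrt d\,r]$, and \eqref{eq:parabola} applies by (ii). Put $t=\sqrt\eps L$ and let $z$ be a lattice point nearest to $(1-2t/R)y$. Then $|z|\le R-t$ and $z\in\Lambda(y,3t)$. By \eqref{eq:parabola}, (i) and \eqref{eq:harnack},
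\[
\tfrac14\kappa r\sqrt\eps L\le\kappa Rt\le f(z)\le C\big(f(y)+Kt^2\big)\le CK\eps L^2 .
\]
This is false for small $\eps$. So $W\ge3\eps L^2$, and hence $u^{Q,0}\ge2\eps L^2$, on $\Lambda(0,4r)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:explode}}
The theorem follows from a criterion for deterministic backgrounds.

\begin{prop}\label{prop:criterion}
Let $\rho>\rho_c$ and let $\sigma$ be bounded. Suppose that, for each $\theta>0$, $\sigma$ is $(\rho,\theta)$-even on $\Lambda(0,r)$ for all large $r$. If at least one particle is active, then the system explodes with positive probability.
\end{prop}
\begin{proof}
Choose $r_0$ so large that, with probability at least $1/2$, the event in Proposition \ref{prop:grow} occurs for every $r\ge r_0$, with $x=0$ and sleeping set $D\setminus\Lambda(0,r)$. Suppose this happens, and let $u_\infty$ be the odometer for the sleeping set $D\setminus\Lambda(0,r_0)$. Then $u_\infty>0$ on $\Lambda(0,4r_0)$. Whenever $u_\infty>0$ on $\Lambda(0,r)$, (C2) shows that $u_\infty$ is also the odometer for $D\setminus\Lambda(0,r)$, so $u_\infty\ge c_1r^2$ on $\Lambda(0,4r)$. By induction, $u_\infty\equiv\infty$.

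Now fix a closed lattice path which starts at an active particle and visits all of $\Lambda(0,r_0)$. With positive probability, the first jump instructions lead the particle along this path, and the marks preceding them vanish, apart from the forced marks on $D$. These topplings are legal, since a site of $D$ holds two particles when it is first toppled. Afterwards the mass is again $\sigma$ and no site of $\Lambda(0,r_0)$ is in the sleeping set. By the restart property and (C2), the conditional probability of explosion is at least $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:explode}]
Let $\sigma$ count the particles of $\eta$, and choose $K\ge2$ with $\rho'=\mathbf E\min(\sigma(0),K)>\rho_c$. By (C2) we may replace $\sigma$ by $\min(\sigma,K)$. Almost surely, the averages of this bounded field over large rectangles with a corner at the origin converge to $\rho'$, by the multiparameter ergodic theorem. By inclusion and exclusion, the hypothesis of Proposition \ref{prop:criterion} holds with $\rho'$, and it survives finite modifications. This proves the first claim. For the second, explosion is a translation-invariant event of positive probability, and the joint law of $\eta$ and the stacks is ergodic.
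\end{proof}

\section{The limit shape}\label{sec:shape}
In this section $\sigma$ is independent Bernoulli$(\rho)$ with $\rho>\rho_c$. The \emph{environment} at a site consists of $\sigma$ and the stack there.

\subsection{Basic properties of arrival times}
The process \emph{woken on} a finite set $A$ has $D=\{\sigma=1\}\setminus A$. It is \emph{confined to} $\Gamma$ if sites off $\Gamma$ do not read their stacks. Each jump wakes at most one particle, so only finitely many transitions occur in finite time. All of these processes use the same environment. For a finite set $S$, put $T_A(S)=\max_{x\in S}T_A(x)$.

\begin{lemma}\label{lem:time}
Let $\Gamma'\subset\Gamma$. Suppose the process woken on $A$ and confined to $\Gamma$ has reached all of $A'$ by time $t_0$. If the process woken on $A'$ and confined to $\Gamma'$ reaches $x\in\Gamma'$ by time $t$, then the first process reaches $x$ by time $t_0+t$. In particular,
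\begin{equation}\label{eq:sub}
T_A(S)\le T_A(A')+T_{A'}(S).
\end{equation}
\end{lemma}
\begin{proof}
Let $q_t(x)$ and $q'_t(x)$ be the lengths of stack read at $x$ in the two processes. It suffices to show $q_{t_0+t}\ge q'_t$. Both are continuous and piecewise linear in $t$, and the inequality holds at $t=0$. Suppose it holds at time $t$, with equality at $x\in\Gamma'$. Then $x$ has emitted the same number of particles in both processes and has received at least as many in the first.

So the first process has at least as many active particles at $x$, unless both have one particle there, asleep in the first and active in the second. That requires $x\in A'\setminus A$ to be initially occupied and to have read no instruction in $(0,\infty)$. But the first process has reached $x$, so $x$ then holds at least two particles. Hence the right derivative of $q_{t_0+t}(x)-q'_t(x)$ is nonnegative, and the inequality persists.
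\end{proof}

\begin{lemma}\label{lem:speed}
For any background of sleepers, the process woken on $A$ reaches a site with $|x|_1\ge n$ by time $t$ with probability at most $C_Ae^{5t-n}$.
\end{lemma}
\begin{proof}
Let $Y_t$ be the sum of $\exp(|\text{position}|_1)$ over the particles which have been active by time $t$. Each of them jumps at rate at most one. A jump, together with the particle it may wake, increases $Y_t$ by at most $2e-1<5$ times the weight of the jumping particle. So $e^{-5t}Y_t$ is a nonnegative supermartingale, and the maximal inequality applies.
\end{proof}

\subsection{A subadditive arrival time}
Let $E(x,r)$ be the event that the process woken on $\Lambda(x,r)$ and confined to $\Lambda(x,Mr)$ reaches all of $\Lambda(x,4r)$ by time $r^{d+3}$. It depends only on the environment in $\Lambda(x,Mr)$. There is $r_0$ such that
\begin{equation}\label{eq:E}
\PP(E(x,r)^c)\le\exp(-r^c)\qquad\text{for }r\ge r_0 .
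\end{equation}
Indeed, by Proposition \ref{prop:grow} we need only bound the time until the confined process stops. This is at most the total length of stack read. By Lemma \ref{lem:noise}, with high probability each site emits at most $Cr^2$ jumps. By a Poisson tail bound, each then reads a length at most $Cr^2$.

Let $R(x)$ be the least $r\ge r_0$ such that $E(x,r')$ holds for all $r'\ge r$. It has a stretched exponential tail. Lemma \ref{lem:time} gives
\begin{equation}\label{eq:poly}
T_{\Lambda(x,r)}(\Lambda(x,r'))\le(r')^{d+4}\qquad\text{for }r'\ge r\ge R(x).
\end{equation}
The cube $S(x)=\Lambda(x,R(x))$ plays the role of the last-wave source in \cite{BR}. Define
\[
\tilde T(x,y)=T_{S(x)}(S(y)).
\]
This field is stationary, and $\tilde T(x,z)\le\tilde T(x,y)+\tilde T(y,z)$ by \eqref{eq:sub}. By \eqref{eq:poly},
\begin{equation}\label{eq:neighbor}
\tilde T(x,y)\le C\big(R(x)^{d+4}+R(y)^{d+4}\big)\qquad\text{for }x\sim y .
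\end{equation}
Let $m_n=\lceil(\log n)^{C_2}\rceil$, with $C_2$ large. By the Borel--Cantelli lemma, almost surely
\begin{equation}\label{eq:Rmax}
R\le m_n\text{ on }\Lambda(0,2n)\text{ for all large }n.
\end{equation}

\begin{prop}\label{prop:kingman}
There is a deterministic norm $\mathcal N$ such that, almost surely, $\tilde T(0,x)=\mathcal N(x)+o(|x|)$.
\end{prop}
\begin{proof}
We first show that, almost surely, for all large $n$,
\begin{equation}\label{eq:lip}
\tilde T(x,y)\le C|x-y|+Cn^{2/3}\qquad\text{for all }x,y\in\Lambda(0,n).
\end{equation}
Define $R_n$ like $R$, but using only the events $E(x,r')$ with $r'\le m_n$. Then $R_n\le\min(R,m_n+1)$, and $R_n=R$ on $\Lambda(0,n)$ for large $n$ by \eqref{eq:Rmax}. Fix a shortest lattice path from $x$ to $y$. The variables $R_n^{d+4}$ along it have bounded means, are at most $(m_n+1)^{d+4}$, and split into $Cm_n$ classes of independent variables. By Hoeffding's inequality, their sum exceeds $C|x-y|+n^{2/3}$ with probability at most $\exp(-n^{1/4})$. Now \eqref{eq:neighbor} and the Borel--Cantelli lemma give \eqref{eq:lip}.

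By \eqref{eq:neighbor}, $\tilde T$ is integrable. Kingman's subadditive ergodic theorem gives a deterministic limit $\mathcal N(z)=\lim_j\tilde T(0,jz)/j$ for each $z\in\Z^d$. The function $\mathcal N$ is subadditive and homogeneous, and it is symmetric because the law of the environment is. Lemma \ref{lem:speed}, applied to each of the countably many possible values of $S(0)$, gives $\mathcal N(z)\ge|z|_1/6$. So $\mathcal N$ extends to a norm on $\R^d$.

Finally fix an integer $k$. Every large $x$ is within $C|x|/k$ of some point $jz$ with $j\in\N$ and $|z|_\infty=k$. There are finitely many such $z$, so \eqref{eq:lip} gives $\limsup|\tilde T(0,x)-\mathcal N(x)|/|x|\le C/k$. Let $k\to\infty$.
\end{proof}

\subsection{Tendrils do not outrun the front}

\begin{lemma}\label{lem:tendril}
Fix a finite set $A$. Almost surely, for all but finitely many $x$,
\[
T_A(S(x))\le T_A(x)+(\log|x|)^C.
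\]
\end{lemma}
\begin{proof}
Let $n=|x|_\infty$ be large, and put $m=m_n$, $w=4Mm$ and $J=\lceil(\log n)^2\rceil$. Then $\Lambda(x,Jw)$ is disjoint from $A$ and contained in $\Lambda(0,2n)$. For $1\le j\le J$, let $\Gamma_j=\Lambda(x,jw)\setminus\Lambda(x,(j-1)w)$. For $y$ with $|y-x|_\infty=jw$, let $I_j(y)$ be the event that the process woken on $\{y\}$ and confined to $\Gamma_j$ reaches all of some cube $\Lambda(z,m)\subset\Gamma_j$ by time $1+m^{d+4}$. This event depends only on the environment in $\Gamma_j$.

\emph{Step 1: $\PP(I_j(y))\ge c$.}
Fix $r_1\ge\max(r_0,M)$ with $\sum_{r\ge r_1}\PP(E(0,r)^c)\le\rho/2$. For $r_1\le r\le m$, let $z_r$ be a lattice point nearest to $y+2Mr(x-y)/(jw)$. Then $|z_r-x|_\infty$ is within $1/2$ of $jw-2Mr$, so $\Lambda(z_r,Mr)\subset\Gamma_j$. Also $|z_{r+1}-z_r|_\infty\le2M+1$, so $\Lambda(z_{r+1},r+1)\subset\Lambda(z_r,4r)$.

With probability at least $\rho/2$, we have $\sigma(y)=1$ and all the events $E(z_r,r)$ occur. In that case, by Lemma \ref{lem:time}, a process confined to $\Gamma_j$ and woken on a superset of $\Lambda(z_{r_1},r_1)$ reaches all of $\Lambda(z_m,m)$ by time $m^{d+4}$.

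There is a closed path in $\Gamma_j$ of bounded length which starts at $y$ and visits all of $\Lambda(z_{r_1},r_1)$. Given any $\sigma$ with $\sigma(y)=1$, with probability at least $c$ the only transitions up to time one are the jumps of the particle from $y$ along this path. The mass is then $\sigma$ again, and all particles on the path are awake. The Markov property at time one gives $\PP(I_j(y))\ge c\rho/2$.

\emph{Step 2: Repeated trials.}
Let $t_j$ be the first time at which the process woken on $A$ enters $\Lambda(x,jw)$, and let $y_j$ be the site it enters. Both are determined by the environment off $\Lambda(x,jw)$. Reveal the environment in $\Gamma_J,\Gamma_{J-1},\dots,\Gamma_1$ in turn. By Step 1,
\[
\PP\big(t_1<\infty\text{ and no }I_j(y_j)\text{ occurs}\big)\le(1-c)^J,
\]
which is summable over $x$.

So for all but finitely many $x$ with $T_A(x)<\infty$, some $I_j(y_j)$ occurs. Since $t_j\le T_A(x)$, Lemma \ref{lem:time} gives $T_A(\Lambda(z,m))\le T_A(x)+1+m^{d+4}$ for some $z\in\Lambda(x,Jw)$. By \eqref{eq:Rmax} we have $R(z)\le m$ and $S(x)\subset\Lambda(z,Jw+m)$. By \eqref{eq:poly}, all of $S(x)$ is reached within a further time $(Jw+m)^{d+4}$.
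\end{proof}

\subsection{Proof of Theorem \ref{thm:shape}}
Almost surely, every stack points to each neighbor infinitely often. So if only finitely many sites are reached, there are only finitely many jumps, and activity stops in finite time.

Otherwise, by Lemma \ref{lem:tendril}, some $S(x)$ is entirely reached. By \eqref{eq:poly}, every site is then reached. In particular $T_A(S(0))$ is finite, and so is $T_{S(0)}(A)$. By \eqref{eq:sub},
\[
|T_A(S(x))-\tilde T(0,x)|\le\max\{T_A(S(0)),\,T_{S(0)}(A)\}\qquad\text{for all }x.
\]
Since $T_A(x)\le T_A(S(x))$, Lemma \ref{lem:tendril} and Proposition \ref{prop:kingman} give $T_A(x)=\mathcal N(x)+o(|x|)$. Finally, $A$ contains a particle with positive probability, so this alternative has positive probability by Theorem \ref{thm:explode}. \qed

\section{Failure of linear growth}\label{sec:counter}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
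Let $\omega\in\{0,1\}^\Z$ be the stationary renewal sequence in which runs of $k$ ones alternate with independent gaps of zeros. A gap has length at least $w$ with probability $w^{-3/2}$, for integers $w\ge1$. Put a sleeper at $x$ when $\omega(x_1)=1$. This background is stationary and ergodic. The gaps have finite mean and $\rho_c<1$, so its density exceeds $\rho_c$ when $k$ is large.

For large $i$, the $i$th gap to the right of the origin begins before $Ci$. By the second Borel--Cantelli lemma, there are almost surely infinitely many $n$ such that $\omega=0$ on $[n,n+w_n]$, where $w_n=\lceil n^{2/3}\rceil$.

Condition on $\omega$, fix such an $n$, and let $t=n^{6/5}$. Give each particle its own rate-one walk, which runs only while the particle is active. By Lemma \ref{lem:speed}, except with probability $C_Ae^{-t}$, only particles from $\Lambda(0,6t)$ are woken by time $t$. For large $n$, the first particle to reach the hyperplane $\{x_1=n+w_n\}$ starts in $\{x_1<n\}$, so it travels a distance at least $w_n$. Hence
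\[
\PP\big(T_A((n+w_n)e_1)\le t\mid\omega\big)\le C_Ae^{-t}+Ct^d\exp(-cw_n^2/t).
\]
Since $w_n^2/t\ge n^{2/15}$, this is summable. So $T_A((n+w_n)e_1)>n^{6/5}$ for infinitely many $n$.
\end{proof}

\end{document}
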